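\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcomm\Hyp{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\pro}[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Biharmonic submanifolds]{Biharmonic submanifolds with parallel normalized mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Chen's conjecture, in all dimensions and codimensions, for submanifolds whose normalized mean curvature vector is parallel: such a biharmonic submanifold of Euclidean or hyperbolic space is minimal. In the sphere we show that the mean curvature vector is parallel as soon as its length exceeds an explicit constant at one point. No completeness is assumed.
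\end{abstract}

\maketitle

A submanifold $x\colon M^n\to\R^N$ is called biharmonic if $\Delta^2x=0$, i.e., if its mean curvature vector $H$ is harmonic. Minimal submanifolds have this property, and B.-Y.~Chen conjectured in \cite{Ch2} that there are no others. The same question is asked in hyperbolic space \cite{CMO}. In the sphere non-minimal examples do exist, and the question raised in \cite{BMO1} is whether $|H|$ has to be constant. These are local problems about an overdetermined system. For properly immersed submanifolds of $\R^N$ the conjecture follows from a maximum principle \cite{AM}, whereas local results have usually been obtained by elimination, with a bound on the dimension or on the number of principal curvatures. See, e.g., \cite{HV,KU,FHZ} and the book \cite{OC}.

\smallskip

In higher codimension, a natural class to consider is the one introduced in \cite{Ch1}. We say that $M$ has \emph{parallel normalized mean curvature}, or is PNMC, if $H/|H|$ is parallel in the normal bundle on the open set where $H\ne0$. The condition is automatic for hypersurfaces, but our subject is arbitrary codimension. There the normal bundle need not be flat, and the codimension cannot in general be reduced, see Section 5. We settle the conjecture for this class.

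\begin{main}
A biharmonic PNMC submanifold of $\R^N$, or of the hyperbolic space $\Hyp^N$, is minimal.
\end{main}

In the sphere, biharmonic PNMC submanifolds were studied in \cite{BMO2}, and one expects that $H$ is always parallel. Here our result is only partial.

\begin{main}
Let $M^n$ be a connected biharmonic PNMC submanifold of the unit sphere $\Sph^N$. If
$$
|H|^2>\frac{4(n-1)}{n(n+8)}
$$
at one point, then $H$ is parallel. In particular $|H|\le 1$ always holds, and if $|H|=1$ at one point, then $M$ is a minimal submanifold of a hypersphere of radius $1/\sqrt2$.
\end{main}

We do not know what happens in $\Sph^N$ when $|H|$ stays below this constant, and we do not prove Chen's conjecture without an assumption on the normal connection.

\smallskip

Both theorems are consequences of a statement which uses, of the normal part of the biharmonic equation, only its component along $H$. In it $A_\xi$ denotes the shape operator in the direction $\xi$, and $e_j$ is an orthonormal frame.

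\begin{main}
Let $M^n$ be a connected PNMC submanifold of a space form such that, for some constant $b$,
$$
4\sum_jA_{\nabla^\perp_{e_j}H}\,e_j+n\grad|H|^2=0,\qquad \pro{\Delta^\perp H}{H}=|A_H|^2-b\,|H|^2 .
$$
Then either $H$ is parallel, or $b>0$ and $|H|^2\le \frac{4(n-1)\,b}{n^2(n+8)}$ at all points.
\end{main}

The proof goes as follows. If $|H|$ is not constant, the first equation forces its gradient lines to be geodesics and lines of curvature. Along one such line, the second fundamental forms of $M$ and of the level sets of $|H|$ solve a closed polynomial system of ODE's. The second equation is an additional polynomial relation, and rather than differentiating it repeatedly, we use analyticity to carry it over to the maximal solution of the system. This solution is defined independently of whether $M$ itself can be extended, and it behaves like the profile curve of a cohomogeneity one submanifold. It either exists for all time, or it ends at the analogue of a singular orbit, where some warping functions $d_i$ vanish. Along the solution $|H|$ increases, which rules out the first alternative. The main point is to rule out the second one. For this we find, for each collapsing direction, a monotone quantity which bounds $\int d_i\,d|H|$, and compare this bound with the flux of $\grad|H|$.

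\smallskip

Theorem A was proved for surfaces in $\R^4$ in \cite{YT}, and for surfaces in $\R^N$ in \cite{Ch3}. In higher dimension and codimension, the earlier results known to us restrict the dimension or the number of principal curvatures, see, e.g., \cite{DZ}. The constant in Theorem B comes from the work of Balmu\c{s}, Montaldo and Oniciuc, see \cite{BMO2}, where $M$ is compact and the inequality is imposed at all points. For hypersurfaces, the ODE's along the gradient lines are familiar from \cite{KU,FHZ}, and they were analyzed in the presence of a group action in \cite{MOR}. The blow up argument in Section 4 is of the type introduced by Keller and Osserman \cite{Ke,Os}. The differential inequality behind it is the one exploited in \cite{AM}.

\smallskip

Section 1 collects the equations and fixes the notation, and in Section 2 we derive the system of ODE's. We exclude a singular end point in Section 3 and solutions defined for all time in Section 4, which completes the proofs. Section 5 contains examples, and Section 6 two further applications.

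\section{\bf Preliminaries}

Let $M^n$ be a connected submanifold, immersed in a space form of curvature $c\in\{-1,0,1\}$ with codimension $k$. We denote by $\alpha$ its second fundamental form, so that $\pro{A_\xi X}{Y}=\pro{\alpha(X,Y)}{\xi}$ and $H=\frac1n\tr\alpha$. Our sign conventions are $\Delta=\Div\grad$ and $\Delta^\perp=\tr(\nabla^\perp)^2$. Then $M$ is biharmonic if and only if (see \cite{CMO,OC})
\begin{gather}
\Delta^\perp H=\sum_j\alpha(A_He_j,e_j)-nc\,H,\label{normal}\\
4\sum_jA_{\nabla^\perp_{e_j}H}\,e_j+n\grad|H|^2=0.\label{tangent}
\end{gather}
Thus a biharmonic submanifold satisfies the equations in Theorem C with $b=nc$.

\smallskip

From now on, until the end of Section 4, we assume that Theorem C fails for $M$. Thus $H$ is not parallel, and since $M$ is PNMC, $|H|$ is not constant. Furthermore, if we set $b_+=\max(b,0)$, the open set
\begin{equation}\label{large}
\Big\{\,|H|^2>\frac{4(n-1)\,b_+}{n^2(n+8)}\,\Big\}
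\end{equation}
is not empty. The differential of $|H|$ cannot vanish identically on \eqref{large}, since otherwise a non-empty level set of $|H|$ would be open and closed in $M$. We can hence choose a non-empty open subset $U$ of \eqref{large} on which $d|H|\neq0$. On $U$ we set
$$
\nu=-\frac H{|H|},\qquad \lambda=\frac n2\,|H|>0,\qquad A=A_\nu,\qquad e=\frac{\grad\lambda}{|\grad\lambda|}.
$$
Then $nH=-2\lambda\nu$ and $\nabla^\perp\nu=0$, and the two equations in Theorem C become
\begin{gather}
Ae=\lambda e,\qquad \tr A=-2\lambda,\label{eigen}\\
\Delta\lambda=\lambda\,(|A|^2-b).\label{laplace}
\end{gather}
Notice that \eqref{eigen} is impossible if $n=1$. Hence $m=n-1$ is positive.

Since $\nu$ is parallel, the Codazzi and Ricci equations imply
\begin{equation}\label{codazzi}
(\nabla_XA)Y=(\nabla_YA)X,\qquad [A,A_\xi]=0\quad\text{for all normal vectors }\xi.
\end{equation}
The remaining shape operators do not have to commute with each other.

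\section{\bf Reduction to an ODE}

\subsection{The gradient lines}
After shrinking $U$, we can assume that $\ker(A-\lambda)$ has constant dimension, and is hence a smooth bundle.

\begin{lem}\label{principal}
On $U$ we have $\nabla_ee=0$, and $\alpha(e,X)=0$ for all $X\perp e$.
\end{lem}
\begin{proof}
We first recall the standard argument which shows that $\lambda$ is a simple eigenvalue. Differentiating $Ae=\lambda e$ gives
$$
(\nabla_XA)e=X(\lambda)\,e+(\lambda-A)\nabla_Xe .
$$
If $X\perp e$ is a local unit vector field with $AX=\lambda X$, this shows that $\pro{(\nabla_XA)e}{X}=0$. But by \eqref{codazzi} the same expression is equal to $\pro{(\nabla_eA)X}{X}=e(\lambda)\neq0$. Thus $\ker(A-\lambda)=\R e$. This line is preserved by all $A_\xi$ since they commute with $A$, which proves the second claim.

Now let $X\perp e$ be arbitrary. Then $X(\lambda)=0$, and hence
$$
0=\pro{(\nabla_XA)e}{e}=\pro{(\nabla_eA)e}{X}=\pro{(\lambda-A)\nabla_ee}{X}.
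$$
Since $\nabla_ee\perp e$, and $\lambda-A$ is an automorphism of $e^\perp$, it follows that $\nabla_ee=0$.
\end{proof}

\subsection{The system along one gradient line}
Define $WX=\nabla_Xe$ for $X\perp e$. This is a symmetric endomorphism of $e^\perp$ since $e$ is normal to the level sets of $\lambda$. We also set
$$
\eta=\alpha(e,e),\qquad B_\xi={A_\xi}_{|e^\perp}.
$$
Fix an integral curve of $e$, defined for $s$ near $0$. By Lemma \ref{principal} it is a geodesic. Using parallel transport along it, we identify $e^\perp$ with $\R^m$ and the normal space of $M$ with $\R^k$. Thus $\nu\in\R^k$ is a constant unit vector. A prime denotes $d/ds$.

By the Gauss equation, the curvature tensor of $M$ satisfies $R(X,e)e=cX+B_\eta X$ for $X\perp e$. The Riccati equation for $W$ is therefore
\begin{equation}\label{riccati}
W'=-W^2-c\Id-B_\eta .
\end{equation}
For vector fields $X,Y\perp e$, the Codazzi equation and $\alpha(e,Y)=0$ imply
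$$
(\nabla_e\alpha)(X,Y)=(\nabla_X\alpha)(e,Y)=-\alpha(WX,Y)+\pro{WX}{Y}\,\eta .
$$
Hence for every constant vector $\xi\in\R^k$
\begin{equation}\label{Bprime}
B_\xi'=\big(\pro{\eta}{\xi}\Id-B_\xi\big)\,W .
\end{equation}
Since $B_\xi'$ is symmetric, $W$ commutes with all $B_\xi$. Finally, $nH=-2\lambda\nu$ and \eqref{eigen} give
\begin{equation}\label{close}
\pro{\eta}{\xi}=-2\lambda\pro{\nu}{\xi}-\tr B_\xi,\qquad \lambda=-\tfrac13\tr B_\nu .
\end{equation}
Thus \eqref{riccati} and \eqref{Bprime} form an autonomous polynomial system for the matrices $W$ and $B_\xi$, with $\xi$ running through a basis of $\R^k$. Although these matrices need not be simultaneously diagonalizable, we only need their diagonal entries.

\begin{lem}\label{diagonal}
There exists a constant orthonormal basis $X_1,\dots,X_m$ of $\R^m$ in which $W(s)$ and $B_\nu(s)$ are diagonal for all $s$.
\end{lem}
\begin{proof}
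Let $\fa(s)$ be the matrix algebra generated by $\Id$, $W(s)$ and all $B_\xi(s)$. If $W$ and the $B_\xi$ lie in a subalgebra containing $\Id$, so do the right hand sides of \eqref{riccati} and \eqref{Bprime}. By uniqueness of solutions, $\fa(s_1)\subset\fa(s_0)$ for all $s_0,s_1$, and hence $\fa=\fa(s)$ does not depend on $s$. We saw that $W(s)$ commutes with all $B_\xi(s)$, and by \eqref{codazzi} the same holds for $B_\nu(s)$. Thus all of the symmetric matrices $W(s)$ and $B_\nu(s)$ lie in the center of $\fa$, and therefore have a common orthonormal eigenbasis.
\end{proof}

We now set
$$
\omega_i=\pro{WX_i}{X_i},\qquad \eta_i=\alpha(X_i,X_i)\in\R^k,\qquad \lambda_i=\pro{\eta_i}{\nu}.
$$
Since $WX_i=\omega_iX_i$, the diagonal entries of \eqref{riccati} and \eqref{Bprime} are
\begin{equation}\label{system}
\omega_i'=-\omega_i^2-c-\pro{\eta}{\eta_i},\qquad \eta_i'=\omega_i\,(\eta-\eta_i),\qquad i=1,\dots,m,
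\end{equation}
where, by \eqref{close},
\begin{equation}\label{defs}
\lambda=-\tfrac13\sum_i\lambda_i,\qquad \eta=-2\lambda\nu-\sum_i\eta_i,\qquad\text{and hence}\quad \pro{\eta}{\nu}=\lambda .
\end{equation}
This is again an autonomous polynomial system, now for the unknowns $(\omega_i,\eta_i)$. The eigenvalues of $A$ are $\lambda,\lambda_1,\dots,\lambda_m$, and $\Div e=\sum\omega_i$. Thus \eqref{laplace} becomes
\begin{equation}\label{constraint}
\lambda''+\Big(\sum_i\omega_i\Big)\lambda'=\lambda\,\Big(\lambda^2+\sum_i\lambda_i^2-b\Big).
\end{equation}

\subsection{The maximal solution}
At this point we no longer need the submanifold. We extend $(\omega_i,\eta_i)$ to a solution of \eqref{system} on a maximal forward interval $[0,s_+)$, where $0<s_+\le\infty$, and define $\lambda$ and $\eta$ on this interval by \eqref{defs}. The solution is real analytic, and \eqref{constraint} holds near $s=0$. Hence \eqref{constraint} holds on all of $[0,s_+)$. Introduce the positive functions
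$$
d_i(s)=\exp\int_0^s\omega_i,\qquad V=d_1\cdots d_m .
$$
Geometrically, these are lengths of Jacobi fields and the volume density of the level sets.

\begin{lem}\label{flux}
There exists a constant $\delta>0$ such that on $[0,s_+)$
$$
(V\lambda')'\ge\delta\,V\lambda^3,\qquad V\lambda'\ge\lambda'(0)>0,\qquad \lambda\ge\lambda(0)>0 .
$$
\end{lem}
\begin{proof}
By \eqref{defs} and the Cauchy--Schwarz inequality,
$$
\lambda^2+\sum_i\lambda_i^2\ge\Big(1+\frac9m\Big)\lambda^2=\frac{n+8}{n-1}\,\lambda^2 .
$$
Since the initial point lies in the set \eqref{large}, the constant $\delta=\frac{n+8}{n-1}-b_+\lambda(0)^{-2}$ is positive. Thus \eqref{constraint} implies that $(V\lambda')'\ge\delta V\lambda^3$ wherever $\lambda\ge\lambda(0)$.

We have $V(0)=1$ and $\lambda'(0)=|\grad\lambda|>0$. On any interval $[0,s_1]$ on which $\lambda'\ge0$, we have $\lambda\ge\lambda(0)$, and hence $V\lambda'$ is increasing there. Thus $\lambda'$ cannot have a first zero, and the claim follows.
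\end{proof}

In the next two sections we show that $s_+$ can be neither finite nor infinite. We will only use \eqref{system}, the relations $\pro\eta\nu=\lambda=-\frac13\sum\lambda_i$, Lemma \ref{flux}, and the maximality of $s_+$. The letter $C$ denotes positive constants which do not depend on $s$.

\section{\bf Solutions with a singular end point}

Although $\omega_i$ and $\eta_i$ may blow up, they are controlled after multiplying by $d_i$.

\begin{lem}\label{bounds}
On $[0,s_+)$ we have $d_i+|d_i'|+|d_i\eta_i|\le Ce^{s}$.
\end{lem}
\begin{proof}
Let $y_i=d_i\eta_i$. Since $d_i'=\omega_id_i$, the equations \eqref{system} are equivalent to
\begin{equation}\label{linear}
d_i''=-c\,d_i-\pro{\eta}{y_i},\qquad y_i'=d_i'\,\eta .
\end{equation}
It follows that $c\,d_i^2+(d_i')^2+|y_i|^2$ is constant. Hence $|d_i'|\le C+d_i$ and $|y_i|\le C+d_i$. Integrating the first inequality proves the claim.
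\end{proof}

The monotone quantity mentioned in the Introduction is
$$
F_i=d_i\,(\lambda-\lambda_i)=\lambda d_i+u_i,\qquad\text{where}\quad u_i=-d_i\lambda_i=-\pro{y_i}{\nu}.
$$
Since $\nu$ is constant and $\pro\eta\nu=\lambda$, the second equation in \eqref{linear} gives $u_i'=-\lambda d_i'$. Therefore
\begin{equation}\label{monotone}
F_i'=\lambda'\,d_i>0 .
\end{equation}

\begin{prop}\label{finite}
The end point $s_+$ is not finite.
\end{prop}
\begin{proof}
Assume that $s_+<\infty$. By Lemma \ref{bounds}, each $d_i$ is Lipschitz and hence has a limit at $s_+$, and there exists a constant $K$ with $|u_i|\le K$ for all $i$. Let $S$ be the set of indices with $d_i\to0$. For $j\notin S$, the functions $\omega_j=d_j'/d_j$ and $\eta_j=y_j/d_j$ are bounded. Since a bounded solution of \eqref{system} can be extended, $S$ is not empty. For $i\in S$ we have
\begin{equation}\label{vanish}
d_i(s)\le C\,(s_+-s).
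\end{equation}

We first claim that
\begin{equation}\label{Fbound}
F_i\le K\qquad\text{for all }i\in S .
\end{equation}
Indeed, by \eqref{monotone},
$$
\Big(\frac{F_i-K}{\lambda}\Big)'=\frac{\lambda'}{\lambda^2}\,(\lambda d_i-F_i+K)=\frac{\lambda'}{\lambda^2}\,(K-u_i)\ge0 .
$$
On the other hand, $(F_i-K)/\lambda=d_i+(u_i-K)/\lambda\le d_i$, and $d_i\to0$. A non-decreasing function with such an upper bound is non-positive, which proves \eqref{Fbound}. We now distinguish two cases.

\smallskip

(a) \emph{$S$ contains two indices $i\ne j$.} Then $V\le C\,d_id_j$. Using Lemma \ref{flux} and \eqref{vanish}, we obtain
$$
F_i'=\lambda'd_i\ge\frac{\lambda'(0)\,d_i}{V}\ge\frac1{C\,d_j}\ge\frac1{C\,(s_+-s)} .
$$
Thus $F_i\to\infty$, contradicting \eqref{Fbound}.

\smallskip

(b) \emph{$S=\{i\}$.} Then $V\le C\,d_i$, and hence $\lambda'\ge 1/(C(s_+-s))$. Thus $\lambda\to\infty$. Since $\lambda_j$ is bounded for $j\ne i$, we have
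$$
3\lambda=-\sum_j\lambda_j=\frac{u_i}{d_i}+O(1),\qquad\text{and hence}\qquad F_i=\big(4\lambda+O(1)\big)\,d_i .
$$
Close to $s_+$ this implies $0<F_i\le5\lambda d_i$, and \eqref{monotone} gives
$$
\frac{F_i'}{F_i}\ge\frac15\,\frac{\lambda'}{\lambda}.
$$
Since $\lambda\to\infty$, it follows again that $F_i\to\infty$, contradicting \eqref{Fbound}.
\end{proof}

\section{\bf Solutions defined for all time}

\begin{prop}\label{infinite}
The end point $s_+$ is not infinite.
\end{prop}
\begin{proof}
Assume that $s_+=\infty$. By Lemma \ref{bounds} we have $V\le Ce^{ms}$.

We first show that $\lambda\to\infty$. Let $I(s)=1+\int_0^sV$, so that $\log I\le ms+C$. Lemma \ref{flux} implies that
$$
V\lambda'\ge\lambda'(0)+\delta\lambda(0)^3\int_0^sV\ge\epsilon\,I
$$
for some $\epsilon>0$, i.e., $\lambda'\ge\epsilon\,I/I'$. By the Cauchy--Schwarz inequality,
$$
s^2\le\int_0^s\frac{I}{I'}\ \cdot\int_0^s\frac{I'}{I}\ \le\ \frac{\lambda(s)}{\epsilon}\,(ms+C),
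$$
and thus $\lambda\to\infty$.

Next, let $a=\sqrt\delta$, $\Theta(s)=\int_0^s\lambda$ and $P=V\lambda\lambda'>0$. By Lemma \ref{flux},
$$
P'\ge V\big((\lambda')^2+a^2\lambda^4\big)\ge2a\,\lambda\,P,\qquad\text{and hence}\qquad P\ge P(0)\,e^{2a\Theta}.
$$
Since $\Theta(s)/s\to\infty$, we have $V\le e^{a\Theta}$ for large $s$. Thus $\lambda\lambda'\ge P(0)\,e^{a\Theta}$ for large $s$. Multiplying by $\lambda=\Theta'$ and integrating, we obtain
$$
\lambda^3\ge\frac{P(0)}{a}\,e^{a\Theta}\qquad\text{for large }s .
$$
But then the positive function $e^{-a\Theta/3}$ has derivative $-\frac a3\lambda e^{-a\Theta/3}$, which is bounded above by a negative constant on a half line. This is a contradiction.
\end{proof}

Propositions \ref{finite} and \ref{infinite} together contradict the assumption made in Section 1, and Theorem C is proved.

\begin{proof}[Proof of Theorem A]
We can assume that $M$ is connected. Since $b=nc\le0$, Theorem C shows that $H$ is parallel. Then \eqref{normal} gives $|A_H|^2=nc\,|H|^2\le0$. Thus $A_H=0$, and $n|H|^2=\tr A_H=0$.
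\end{proof}

\begin{proof}[Proof of Theorem B]
The first claim is Theorem C with $b=n$. Since $4(n-1)<n(n+8)$, it applies whenever $|H|\ge1$ at some point. In that case $H$ is parallel, and \eqref{normal} gives
$$
n|H|^2=|A_H|^2\ge\frac{(\tr A_H)^2}{n}=n|H|^4 .
$$
Hence $|H|=1$ and $A_H=\Id$. If $x\colon M\to\Sph^N\subset\R^{N+1}$ denotes the immersion, it follows that $v=x+H$ is constant, with $|v|^2=2$ and $\pro xv=1$. Thus $M$ lies in a hypersphere of radius $1/\sqrt2$. Since $H=v-x$ is normal to this hypersphere, $M$ is minimal in it.
\end{proof}

\section{\bf Examples}

\subsection{Example 1}
We show that the PNMC condition, even together with \eqref{tangent}, does not allow one to reduce the problem to hypersurfaces. Let $\gamma=(r_1,\dots,r_m,z)$ be a unit speed curve in $\R^{m+1}$ with $r_i>0$, and consider the torus invariant submanifold
$$
M^{m+1}=\big\{(r_1e^{i\theta_1},\dots,r_me^{i\theta_m},z)\big\}\subset\C^m\times\R .
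$$
Along $\gamma$, the normal space of $M$ is the orthogonal complement of $\gamma'$ in $\R^{m+1}$. Normal fields which are parallel along $\gamma$ extend, by the torus action, to parallel normal fields on $M$. If $E_i$ is the standard basis of $\R^{m+1}$, and $E_i^\perp$ the component orthogonal to $\gamma'$, then
$$
\eta=\gamma'',\qquad \eta_i=-\frac{E_i^\perp}{r_i},\qquad \omega_i=\frac{r_i'}{r_i}.
$$
Now let $(\gamma,\nu)$ be a solution of
$$
\gamma''=-2\lambda\nu+\sum_{i=1}^m\frac{E_i^\perp}{r_i},\qquad \nu'=-\lambda\gamma',\qquad\text{where}\quad\lambda=\frac13\sum_{i=1}^m\frac{\pro{E_i}{\nu}}{r_i}.
$$
These equations preserve the condition that $\gamma'$ and $\nu$ are orthonormal. They imply that $\nu$ is parallel, $nH=-2\lambda\nu$, and $A_\nu\gamma'=\lambda\gamma'$. Hence $M$ is PNMC and satisfies \eqref{tangent}. Choose the initial values
$$
r_i=1,\qquad \gamma'=\tfrac1{\sqrt2}(E_1+E_{m+1}),\qquad \nu=\tfrac1{\sqrt2}(E_1-E_{m+1}).
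$$
Then $\lambda\neq0$ and $3\lambda'=\sum\omega_i(\lambda_i-\lambda)=-\frac23$ at $s=0$, so $|H|$ is not constant. Furthermore, $\eta_1,\dots,\eta_m$ span the normal space, and thus $M^n\subset\R^{2n-1}$ does not lie in a hyperplane. In these examples $d_i=r_i$, and an end point as in Section 3 is a point where $\gamma$ reaches a singular orbit of the torus. By Theorem A, none of them satisfies \eqref{normal}.

\subsection{Example 2}
The products $\Sph^p(1/\sqrt2)\times\Sph^q(1/\sqrt2)\subset\Sph^{n+1}$, with $p+q=n$ and $p\ne q$, have principal curvatures $\pm1$. They are therefore biharmonic, with parallel mean curvature vector of length $|p-q|/n$. For $|p-q|=1$ this lies below the constant in Theorem B. Thus the range left open there does contain non-minimal solutions. The question which remains is whether it contains one with non-constant $|H|$.

\section{\bf Further applications}

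\subsection{Proper mean curvature vector}
Let $M^n\subset\R^N$ be a connected PNMC submanifold with $\Delta H=-b\,H$ for some constant $b$. This is the equation satisfied by submanifolds of null 2-type \cite{Ch2}. Its tangential part is \eqref{tangent}, and its normal part is \eqref{normal} with $nc$ replaced by $b$. Hence Theorem C applies. If $b\le0$, it follows as in the proof of Theorem A that $M$ is minimal. If $b>0$, then $H$ is parallel as soon as $|H|^2>\frac{4(n-1)b}{n^2(n+8)}$ at one point.

\subsection{Adding a parallel normal field}
In Theorem A one can allow the direction of $H$ to vary, as long as its derivative stays in a parallel line.

\begin{prop}
Let $M$ be a connected biharmonic submanifold of $\R^N$ or $\Hyp^N$. If there exists a parallel unit normal field $\nu$ such that $\nabla_X^\perp H\in\R\nu$ for all $X$, then $M$ is minimal.
\end{prop}
\begin{proof}
Write $nH=nH_0-2\lambda\nu$ with $H_0\perp\nu$. Then $H_0$ is parallel. If $\lambda$ is constant, $H$ is parallel and we conclude as in the proof of Theorem A. Otherwise, after changing the sign of $\nu$ if necessary, there exists an open set on which $\lambda>0$ and $d\lambda\ne0$.

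Since $|H_0|$ is constant, \eqref{tangent} again implies \eqref{eigen}. The derivation of \eqref{system} is then unchanged, except that the constant vector $nH_0$ is added to the formula for $\eta$ in \eqref{close} and \eqref{defs}. This does not affect the relation $\pro\eta\nu=\lambda$. By the Ricci equation, $B_{H_0}$ also lies in the center of $\fa$, and we choose the basis in Lemma \ref{diagonal} so that it is diagonal as well. The inner product of \eqref{normal} with $H$ then becomes
$$
\frac4{n^2}\,\lambda\,\frac{(V\lambda')'}{V}=\pro{\eta}{H}^2+\sum_i\pro{\eta_i}{H}^2-nc\,|H|^2 ,
$$
where $H=H_0-\frac{2\lambda}n\nu$. By analyticity, this identity holds along the maximal solution. Since $\eta+\sum\eta_i=nH$ and $c\le0$, its right hand side is at least $n|H|^4\ge16\lambda^4/n^3$. Thus the conclusion of Lemma \ref{flux} holds with $\delta=4/n$, and Propositions \ref{finite} and \ref{infinite} give a contradiction.
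\end{proof}

This applies, for example, to a submanifold of codimension two in $\Hyp^N$ which lies in a horosphere or in an equidistant hypersurface. Indeed, one can locally take for $\nu$ its unit normal inside that hypersurface, since the component of $H$ normal to an umbilical hypersurface is parallel. Such a submanifold is never minimal in $\Hyp^N$, unless the hypersurface is totally geodesic, and hence is not biharmonic either.

\end{document}
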